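\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\def\K{\mathcal{K}}
\def\PP{\mathcal{P}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\T{\mathbb{T}}
\def\W{\mathbb{W}}
\def\G{\mathbb{G}}
\def\m{\mathfrak{m}}
\def\Pt{\mathrm{Pt}}
\def\Comp{\mathrm{Comp}}
\def\Spec{\mathrm{Spec}\,}
\def\THH{\mathrm{THH}}
\def\TC{\mathrm{TC}}
\def\can{\mathrm{can}}
\def\ch{\mathrm{ch}}
\def\ra{\rightarrow}
\def\lra{\longrightarrow}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}
\title[A nilpotence theorem for $K$-theory]{A nilpotence theorem for the
$K$-theory of commutative ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

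\begin{abstract}
We determine the geometric points of the $T(n+1)$-local algebraic $K$-theory of
an arbitrary commutative ring spectrum of height $n \geq 1$: they correspond to
the connected components of its $T(n)$-localization. We also compute the Morava
homology of $K$-theory modulo nilpotent elements. It is a ring of locally
constant functions on the set of components of the cyclotomic extension. In
particular, Suslin's rigidity theorem holds up to nilpotence at every height.
The duality involution acts on these functions through $-1 \in \Z_p^\times$, and
we spell this out for $K(ku)$ and $K(ko)$.
\end{abstract}

\maketitle

\section{Introduction}
Algebraic $K$-theory raises the chromatic height of a commutative ring spectrum
by one. This was predicted by Ausoni and Rognes \cite{AR1,AR2} and proved in
\cite{CMNN2,LMMT,Y,BSY}. It is the reason why $K(ku)$, the $K$-theory of the
bimonoidal category of complex vector spaces \cite{BDRR}, is regarded as a form
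of elliptic cohomology \cite{BDR}. Richter \cite{Ri} constructed an involution
on the $K$-theory of such categories and showed that it is non-trivial on $K(ku)$
and $K(ko)$. Her argument is rational, so it says nothing about the new periodic
classes.

The redshift theorem guarantees that such classes exist, but it does not say
which classes are periodic. In some examples this can be read off from a
calculation. For instance, for $p \geq 5$ the mod $(p,v_1)$ homotopy of $K(ku)$ is
finitely generated over a polynomial algebra on a class $b$ with
$b^{p-1} = -v_2$ \cite{A}. For ordinary rings there is a general answer, which
rests on Suslin's rigidity theorem \cite{Su} and Thomason's descent theorem
\cite{Th}. Under suitable finiteness assumptions Bott periodic $K$-theory is
built from \'etale cohomology, and up to nilpotent elements only $H^0$ matters.
This group records the connected components after adjoining roots of unity.
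Clausen, Mathew, Naumann and Noel point out that no analogue of rigidity is known
for ring spectra \cite[\S 1]{CMNN1}.

We show that the classical answer persists at all heights. Let $p$ be any prime
and let $R$ be any $T(n)$-local commutative ring spectrum with $n \geq 1$. Write
$\Comp(R)$ for the profinite set of connected components of $\Spec \pi_0R$ and
$\Pt$ for the space of geometric points in the sense of Burklund, Schlank and
Yuan \cite{BSY}. Our main result, Theorem \ref{thm:main}, gives a homeomorphism
$$ \Pt(L_{T(n+1)}K(R)) \cong \Comp(R) $$
and an isomorphism of graded rings
$$ \pi_*(E \otimes M \otimes K(R))/(\text{nilpotent elements}) \cong
C(\Comp(R[\omega]), \bar{\F}_p)[u^{\pm 1}].$$
Here $E$ is the Lubin-Tate spectrum of height $n+1$ over $\bar{\F}_p$, $M$ is a
Moore ring spectrum of type $n+1$, $R[\omega]$ is the infinite cyclotomic
extension of height $n$, and $C$ stands for locally constant functions. No
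finiteness, evenness or regularity is assumed. Thus, if $R$ is connected, then
\emph{every} map to a non-zero $T(n)$-local commutative ring spectrum detects
nilpotence in $T(n+1)$-local $K$-theory. This is special to ring spectra: rigid
tensor categories need not even satisfy redshift \cite{Ra}. An earlier nilpotence
theorem, for the integral groups $K_*(S)$, is due to Blumberg and Mandell
\cite{BlM}.

After some recollections we prove a valuative form of the chromatic
Nullstellensatz in Section \ref{sec:val}. In Section \ref{sec:char} we combine
it with the cyclotomic Frobenius to show that every geometric point of $K(R)$
comes from a geometric point of $R$. Sections \ref{sec:groups} and
\ref{sec:rigid} treat Lubin-Tate spectra, and Section \ref{sec:main} contains the
main theorem. At the end we return to the involution.

The method requires no calculation of topological Hochschild homology. Its price
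is that it gives no information on the nilpotent classes, and that it does not
cover $n=0$.

\section{Geometric points of commutative ring spectra} \label{sec:points}
Throughout, $k = \bar{\F}_p$ and `commutative' means $\mathbb{E}_\infty$. In this
section and the next we fix a height $m \geq 1$. Here ring spectra are
commutative and $T(m)$-local, and modules, tensor products and colimits are
formed $T(m)$-locally. On complex orientable ring spectra and their modules,
$T(m)$-localization is $K(m)$-localization \cite{Ho}.

For a perfect $k$-algebra $B$ let $E_m(B)$ be the Lubin-Tate spectrum of the
Honda formal group \cite{Lu}, so that
$\pi_*E_m(B) = W(B)[[u_1,\ldots,u_{m-1}]][u^{\pm1}]$ with $|u|=2$. We write
$\m = (p,u_1,\ldots,u_{m-1})$ and denote by $N/\m$ the iterated cofibre of this
sequence on a module $N$. We choose a generalized Moore spectrum $M$ of type $m$
with an $\mathbb{E}_4$-structure \cite{B}. Then $\pi_*(E_m(k) \otimes M)$ is the
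quotient of $\pi_*E_m(k)$ by an $\m$-primary ideal.

\begin{defn} \cite[\S 1.1]{BSY}
A \emph{(geometric) point} of $A$ is a map $y \colon A \ra E_m(L)$ with $L$ an
algebraically closed field. Two points are identified if
$E_m(L) \otimes_A E_m(L') \neq 0$. The set of points is $\Pt(A)$.
\end{defn}

We write $N_y = N \otimes_A E_m(L)$. The \emph{support} of $N$ is the set of $y$
with $N_y \neq 0$.

\begin{thm} \cite[\S\S 1.1, 1.3, proposition 2.2]{BSY} \label{thm:bsy}
\begin{enumerate}
\item The set $\Pt(A)$ is a compact Hausdorff space whose closed subsets are the
images of the $\Pt(A')$ for $A$-algebras $A'$. It is non-empty if $A \neq 0$.
\item A map of compact $A$-modules that vanishes at every point is
$\otimes$-nilpotent. A map $A \ra A'$ detects nilpotence if and only if it is
surjective on points.
\item The functor $E_m(-)$ from perfect $k$-algebras to $E_m(k)$-algebras is fully
faithful, with right adjoint $A^\flat = \lim_{x \mapsto x^p} \pi_0A/\m$. Its image
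consists of the $A$ with $A/\m$ even and $\pi_0(A/\m)$ perfect. The points of
$E_m(B)$ are those of $\Spec B$.
\item Let $E_m(k)\{z\}$ be the free algebra on a class of degree zero. There is a
map $E_m(k)\{z\} \ra E_m(B)$ which induces the perfection on $\pi_0(-)/\m$.
\item Maps from the spherical Witt vectors $\W(B)$ to any $p$-complete commutative
ring spectrum $A$ correspond to ring maps $B \ra \pi_0A/p$.
\end{enumerate}
\end{thm}

We will use the following consequences without comment. A point $y$ of $A$ lifts
to $A'$ if and only if $A'_y \neq 0$. A filtered colimit of non-zero ring spectra
is non-zero, so a point of a filtered colimit is determined by its restrictions.
By (2), a compact module with empty support is zero, an element of
$\pi_*(A \otimes M)$ that is nilpotent at every point is nilpotent, and an
idempotent of $\pi_0A$ is determined by its values at the points.

\begin{defn}
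A subset of $\Pt(A)$ is \emph{split} if it is the set on which some idempotent of
$\pi_0A$ has the value $1$.
\end{defn}

\begin{lem} \label{lem:split}
If two compact $A$-modules $Q_1$ and $Q_2$ have complementary supports, then these
supports are split.
\end{lem}
\begin{proof}
Let $\Gamma_i \ra A \ra A_i$ be the finite localization away from $Q_i$. The
points of the $A$-algebra $A_i$ are those outside the support of $Q_i$. Hence
$A_1 \otimes_A A_2$ has no points and is zero. The compact module
$Q_1 \otimes_A Q_2$ has empty support, so it vanishes, and so does
$\Gamma_1 \otimes_A \Gamma_2$. Therefore $A \simeq A_1 \times A_2$.
\end{proof}

\section{A valuative criterion} \label{sec:val}
Geometric points take values in fields. We need points with values in valuation
rings, in the spirit of the arc topology \cite{BM}. To this end we repeat the
construction of \cite[\S 1.3]{BSY}, but without the step that cuts the spectrum
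into pieces.

\begin{defn}
A map $A \ra A'$ is \emph{tight} if it is surjective on points and if every subset
of $\Pt(A)$ with split preimage is split.
\end{defn}

\begin{lem} \label{lem:transfinite}
Transfinite composites of tight maps are tight.
\end{lem}
\begin{proof}
Only the limit step $A' = \mathrm{colim}\, A_\alpha$ needs an argument. The fibres
of $A'$ are filtered colimits of non-zero ring spectra, so $\Pt(A')$ maps onto
each $\Pt(A_\alpha)$. An idempotent of $\pi_0A'$ gives one of
$\pi_0(A' \otimes M)$, and this comes from an idempotent of some
$\pi_0(A_\alpha \otimes M)$. Now apply Lemma \ref{lem:split} to the two summands
of $A_\alpha \otimes M$.
\end{proof}

The second part of the next lemma uses the idempotents of J.~Smith
\cite[appendix C]{Rav}. Schur functors are used to control supports in a rational
setting in \cite{Hy}.

\begin{lem} \label{lem:tight}
A map $A \ra A'$ is tight in each of the following cases.
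\begin{enumerate}
\item It has a retraction as a map of $A$-modules.
\item The module $A'$ is the colimit of perfect modules
$A = C_0 \ra C_1 \ra \ldots$, and each $(C_i/C_{i-1})_y$ is even and free, of a
rank that is independent of the point $y$.
\item We have $A' = A \otimes_{E_m(k[s^{1/p^\infty}])} E_m(k)$, where
$s \in A^\flat$ vanishes at all points of $A$.
\end{enumerate}
\end{lem}
\begin{proof}
In all cases the fibres $A'_y$ are non-zero. Let $U \subset \Pt(A)$ and let
$\varepsilon \in \pi_0A'$ be an idempotent that defines the preimage of $U$. Its
image in $\pi_0A'_y$ is $1$ for $y \in U$ and $0$ otherwise.

(1) The idempotents $\varepsilon \otimes 1$ and $1 \otimes \varepsilon$ of
$A' \otimes_A A'$ have the same values and hence agree. Applying the retraction to
one factor shows that $\varepsilon$ lies in the subring $\pi_0A$.

(2) The image of $\varepsilon$ in $\pi_0(A' \otimes M)$ comes from a map of
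$A \otimes M$-modules $A \otimes M \ra C_i \otimes M$. Let $N$ be its cofibre and
let $r$ be the rank of the fibres of $C_i$. By evenness $(C_i)_y \ra A'_y$ is split
injective. So for $y \in U$ our map becomes the inclusion of the unit, and $N_y$
is an even free $E_m(L) \otimes M$-module of rank $r-1$. For $y \notin U$ it
becomes zero, and $N_y$ has an even free summand of rank $r$.

The hook lengths of the partition $(r(p-1), (r-1)(p-1), \ldots, p-1)$ are prime to
$p$. Its Young symmetrizer therefore gives an idempotent
$\lambda \in \Z_{(p)}[\Sigma_q]$, where $q$ is the size of the partition. As there
are $r$ rows, $\lambda$ annihilates $(\Z_{(p)}^{j})^{\otimes q}$ if and only if
$j<r$. The homotopy category of $A \otimes M$-modules is symmetric monoidal, so we
can form the compact module $\lambda N^{\otimes q}$. Its support is the complement
of $U$. In the same way $1-\varepsilon$ yields a compact module with support $U$,
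and Lemma \ref{lem:split} applies.

(3) The algebra $A'$ is the colimit of the cofibres $A_j = A/[s]^{1/p^j}$. These
are commutative $A$-algebras, because they are obtained by base change from
pointed monoid algebras. The image of $\varepsilon$ comes from an idempotent of
some $\pi_0(A_j \otimes M)$. At each point the latter ring becomes the local ring
$\pi_0(E_m(L) \otimes M)$, and the idempotent is $1$ precisely over $U$. Apply
Lemma \ref{lem:split} to the two summands of $A_j \otimes M$.
\end{proof}

\begin{cor} \label{cor:telescope}
The map $A \ra L_{K(m)}A$ is bijective on idempotents.
\end{cor}
\begin{proof}
It is bijective on points. The map $A \ra A \otimes MU$ factors through it and is
tight by Lemma \ref{lem:tight} (2).
\end{proof}

\begin{prop} \label{prop:cover}
Every $E_m(k)$-algebra $A$ admits a tight map to some $E_m(B)$.
\end{prop}
\begin{proof}
We use three operations. First, we can kill a class in $\pi_1A$ by attaching an
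$\mathbb{E}_\infty$-cell. The result has a filtration with quotients
$A \otimes (S^2)^{\otimes i}_{h\Sigma_i}$, and these are finite, even and free
\cite{St,Re}. Second, given a class in $\pi_0A$, we can form the pushout along the
map of Theorem \ref{thm:bsy} (4). The ring $\pi_0E_m(k)\{z\}/\m$ is polynomial
\cite{St}, so its perfection has a basis containing $1$ and the map has a linear
retraction. Third, we can kill an element of $A^\flat$ that vanishes at all
points. By Lemma \ref{lem:tight} all three operations are tight.

Apply them to all available elements and repeat this $\omega_1$ times. Homotopy
groups and $(-)^\flat$ commute with $\omega_1$-filtered colimits. We therefore get
a tight map $A \ra A'$ such that $A'$ is even, $E_m(A'^\flat) \ra A'$ is surjective
on $\pi_0$, and no non-zero element of $A'^\flat$ vanishes at all points. If an
element of $W(A'^\flat)[[u_1,\ldots,u_{m-1}]]$ maps to zero in $\pi_0A'$, then its
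Teichm\"uller coefficients vanish at all points, so it is zero. Hence
$A' \simeq E_m(A'^\flat)$.
\end{proof}

By a \emph{valuation ring} we will mean the ring of integers $V$ of a complete,
algebraically closed, non-trivially valued field $C \supset k$ of rank one.

\begin{cor} \label{cor:val}
Let $A$ be an $E_m(k)$-algebra and let $\tau \in \pi_0A$. Assume that
$\tau^N \notin \tau^{N+1}\pi_0(A \otimes M)$ for all $N$. Then there is a map
$A \ra E_m(V)$, with $V$ a valuation ring, such that the image of $\tau$ in $V$ is
neither zero nor a unit.
\end{cor}
\begin{proof}
Let $U$ be the set of points at which $\tau$ is non-zero modulo $\m$. If $U$ were
split, then $\tau$ would be invertible on one factor of $A \otimes M$ and nilpotent
on the other, contrary to the assumption. For a tight map $A \ra E_m(B)$ the
quasi-compact open set $\{\tau \neq 0\}$ of $\Spec B$ is therefore not closed. So
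there are primes $\mathfrak{p} \subset \mathfrak{q}$ of $B$ with
$\tau \in \mathfrak{q} \setminus \mathfrak{p}$. Choose a valuation that dominates
$(B/\mathfrak{p})_{\mathfrak{q}}$, pass to the rank one subquotient of its ring in
which $\tau$ is a non-zero non-unit, and take the completed algebraic closure.
\end{proof}

\section{Characters of $K(R)$} \label{sec:char}
From now on $n \geq 1$ and $h = n+1$. We abbreviate $E(B) = E_h(B)$,
$F(B) = E_n(B)$, $E = E(k)$ and $F = F(k)$. The ideal $\m$ and the Moore spectrum
$M$ refer to height $h$. For a commutative ring spectrum $R$ we put
$$ \K(R) = L_{T(h)}K(R), \qquad \K_E(R) = L_{K(h)}(E \otimes K(R)), \qquad
\PP(R) = \Pt(\K_E(R)).$$
We represent the elements of $\PP(R)$ by maps of $E$-algebras $\K_E(R) \ra E(L)$.

\begin{thm} \label{thm:input}
\begin{enumerate}
\item[]
\item \cite{LMMT,CMNN2} If $R$ is $T(h)$-acyclic, then
$\K(R) \simeq \K(L_{T(n)}R)$.
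\item \cite[\S 4]{LMMT} If $R$ is connective, then the trace $K(R) \ra \TC(R)$ is a
$T(h)$-equivalence.
\item \cite[theorem 2.7]{CMM} The functor $\TC/p$ preserves colimits of connective
cyclotomic spectra.
\end{enumerate}
\end{thm}

By (1), $\K$ takes $T(n)$-local filtered colimits to $T(h)$-local ones, and
$\K(\tau_{\geq 0}R) \simeq \K(R)$ if $R$ is $T(h)$-acyclic. We use the cyclotomic
spectra of \cite{NS}, and we recall that the trace is a map of commutative ring
spectra \cite{BGT}.

Let the circle $\T$ act trivially on $e = \tau_{\geq 0}E$ and put
$\Lambda = e^{t\T}$. For an algebraically closed field $L \supset k$ we define
$e_L$ and $\Lambda_L$ from $E(L)$ in the same way. We have
$$ \pi_*\Lambda = \pi_0E[[\tau]][t^{\pm 1}], \qquad |t| = -2, \quad \tau = ut.$$
We choose the coordinate $\tau$ on the formal group $\G$ of $E$ so that
\begin{equation} \label{eq:pseries}
[p](\tau) \equiv \tau^{p^h} \bmod \m, \qquad
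[p](\tau) \equiv u_n\tau^{p^n} \bmod (p,u_1,\ldots,u_{n-1},\tau^{p^n+1}).
\end{equation}
The $K(h)$-localization of an $e$-module is obtained by inverting $u$ and
completing at $\m$. Put $d = [p](\tau)/\tau$. The $\Lambda$-algebra
$e^{tC_p} \simeq \Lambda/d$ has a residual action of $\T/C_p \cong \T$ with
homotopy fixed points $\Lambda$ \cite[lemma II.4.2]{NS}.

\begin{defn}
For a commutative $\Lambda$-algebra $O$ let $Z(O) = e^{tC_p} \otimes_\Lambda O$,
with the residual circle action. We put
$$ O^\sharp = L_{K(n)}Z(O), \qquad O^\eta = L_{K(h)}(Z(O)^{h\T}).$$
\end{defn}

The skeleton filtration of $B\T$ identifies $Z(O)^{h\T}$ with the $d$-adic
completion of $O$. Thus $O^\eta/\m$ arises from $O/\m$ by completing at $\tau$ and
then inverting $\tau$. Note that $Z(O)$ is $T(h)$-acyclic by \eqref{eq:pseries}.

A map $r \ra Z(O)$ from a connective commutative ring spectrum extends uniquely to
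an equivariant map $\THH(r) \ra Z(O)$ \cite[proposition IV.2.2]{NS}. This gives
$K(r) \ra \THH(r)^{h\T} \ra Z(O)^{h\T}$. For $r = \tau_{\geq 0}Z(O)$ we obtain a map
of $E$-algebras, the \emph{character}
$$ \ch_O \colon \K_E(O^\sharp) \lra O^\eta,$$
which is natural in $O$.

\begin{rem}
The idea of detecting redshift on the $K$-theory of a Tate construction is due to
Yuan \cite{Y}. The notation is modelled on prisms \cite{BS}: $O^\sharp$ plays the
role of an untilt.
\end{rem}

\begin{defn}
A commutative $\Lambda_L$-algebra $O$ is \emph{valuative} if it is even and
$\pi_0O \cong \pi_0E(V)$ as a $\pi_0E(L)$-algebra, where $V \supset L$ is a
valuation ring in which the image $\bar\tau$ of $\tau$ is a non-zero non-unit.
\end{defn}

\begin{lem} \label{lem:sharp}
If $O$ is valuative and $C$ is the fraction field of $V$, then $O^\eta \simeq E(C)$
and $O^\sharp$ is a Lubin-Tate spectrum of height $n$ with residue field $C$.
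\end{lem}
\begin{proof}
The first claim follows from Theorem \ref{thm:bsy} (3). Let
$I = (p,u_1,\ldots,u_{n-1})$. By \eqref{eq:pseries} we have
$$ d = \tau^{p^n-1}(a u_n + \tau^{p^h-p^n}) \quad \text{ in } \pi_0O/I = V[[u_n]]$$
with $a$ a unit. By Weierstrass preparation the second factor is a unit multiple
of $u_n - \alpha$, where $|\alpha| = |\bar\tau|^{p^h-p^n}$. The class $v_n$ is a
unit multiple of $u_n\tau^{p^n-1}$. Hence $\pi_*(O^\sharp/I) = C[t^{\pm1}]$, via the
map $\theta \colon V[[u_n]] \ra V$ with $\theta(u_n) = \alpha$. The formal group
$\G_\alpha = \theta_*\G$ has height $n$ over $C$. By \cite[theorem 5.0.2]{Lu} its
Lubin-Tate spectrum maps to $O^\sharp$. This map is an equivalence modulo $I$ and
hence an equivalence.
\end{proof}

The spectrum $E(V)$ itself is not valuative, because $u$ is invertible in it. The
next lemma lets us exchange one periodicity for another.

\begin{lem} \label{lem:roof}
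Let $P \leftarrow D \ra Y$ be maps of commutative ring spectra. Assume that the
fibre of $D \ra P$ is $1$-connective, that $\pi_2P$ contains a unit and that
$\pi_{-1}Y = 0$. Then there is an even commutative $P$-algebra $O$ with
$\pi_0O \cong \pi_0Y$ as $\pi_0D$-algebras. For every endomorphism of $Y$ under $D$
there is an endomorphism of $O$ under $P$ with the same effect on $\pi_0$.
\end{lem}
\begin{proof}
Use the small object argument to factor $D \ra Y$ as $D \ra D' \ra Y$, where $D'$ is
built from $D$ by attaching $\mathbb{E}_\infty$-cells along classes of degrees $-1$
and $0$, and where the fibre of $D' \ra Y$ has no homotopy in these two degrees.
Then $\pi_0D' = \pi_0Y$ and $\pi_{-1}D' = 0$. Put $O = P \otimes_D D'$.

The attachment of a cell of dimension $i \in \{0,1\}$ to an algebra $A$ has a
filtration with quotients $A \otimes (S^i)^{\otimes w}_{h\Sigma_w}$. By transfinite
induction, $(-) \otimes_D D'$ therefore preserves modules whose underlying spectrum
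is $1$-connective. So $D' \ra O$ has a $1$-connective fibre and is an isomorphism on
$\pi_0$ and $\pi_{-1}$. As $O$ is periodic, it is even. Finally, $D \ra D'$ has the
left lifting property with respect to $D' \ra Y$, so an endomorphism of $Y$ under
$D$ lifts to $D'$.
\end{proof}

\begin{defn}
Let $R$ be $T(n)$-local. A \emph{chart} for a point $y \colon \K_E(R) \ra E(L)$
consists of a valuative $\Lambda_L$-algebra $O$ and a map
$\rho \colon \tau_{\geq 0}R \ra Z(O)$ such that $\ch_O \circ \K_E(\rho)$ is homotopic
to $y$ followed by the unit $E(L) \ra O^\eta$.
\end{defn}

Suppose that $R$ is a $\W(B)$-algebra. As $\pi_0O/p$ is $d$-adically complete,
Theorem \ref{thm:bsy} (5) shows that the restriction of $\rho$ to $\W(B)$ lifts
uniquely to $O$. For $B=k$ the lift is the structure map $\W(k) \ra \Lambda \ra O$
composed with an automorphism of $k$. We call this automorphism the \emph{twist} of
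the chart.

\begin{prop} \label{prop:chart}
Every point $y$ has a chart. If $R$ is a $\W(k)$-algebra, then $y$ has two charts
whose twists differ by the Frobenius of $k$.
\end{prop}
\begin{proof}
Let $r = \tau_{\geq 0}R$. The point $y$ gives a map $K(r) \ra e_L$. Endow $K(r)$ and
$e_L$ with the trivial cyclotomic structure and use the trace to form the connective
cyclotomic commutative ring spectrum
$$ X = (\THH(r) \otimes_{K(r)} e_L)^\wedge_p.$$
By Theorem \ref{thm:input} (3), $\TC(X)$ agrees with $\TC(r) \otimes_{K(r)} e_L$
modulo $p$. By part (2) its $K(h)$-localization is $E(L)$. Recall that $\TC(X)$ is
the equalizer of $\varphi, \can \colon X^{h\T} \ra X^{t\T}$. The fibre
$\Sigma X_{h\T}$ of $\can$ is $1$-connective. It is also $K(h)$-acyclic, since $X$ is
an $r$-module. Hence $X^{t\T}$ is not $K(h)$-acyclic.

Let $D$ be the limit of the infinite diagram of commutative $e_L$-algebras
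$$ X^{h\T} \xrightarrow{\ \varphi\ } X^{t\T} \xleftarrow{\can} X^{h\T}
\xrightarrow{\ \varphi\ } X^{t\T} \xleftarrow{\can} X^{h\T}
\xrightarrow{\ \varphi\ } \cdots$$
For $j \geq 0$ let $q_j \colon D \ra X^{t\T}$ be the projection to the $j$-th copy of
$X^{h\T}$ followed by $\can$. The map $q_0$ is the limit of a tower of base changes
of $\can$, so its fibre is $1$-connective. In particular, $\tau$ lifts uniquely to
$\pi_0D$. As $\varphi(\tau) = [p](\tau)$, we have $q_j(\tau) = [p^j](\tau)$.

We claim that $L_{K(h)}D$ and $\tau$ satisfy the assumption of Corollary
\ref{cor:val}. Otherwise there is a relation $u^a\tau^N = \tau^{N+1}z$ in
$\pi_{2a}(D \otimes M)$. Apply $q_j$ and multiply by $t^a$. This gives
$$ \tau^a \cdot [p^j](\tau)^N = [p^j](\tau)^{N+1} z_j \quad \text{ in }
\pi_0(X^{t\T} \otimes M) = \pi_0(X^{h\T} \otimes M),$$
where the exponent $a$ does not depend on $j$. In this ring the elements of $\m\tau$
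are nilpotent, because those of $\m u$ are nilpotent in $\pi_*(e \otimes M)$. If
$p^{hj} > a$, it follows that
$$ \tau^{a+Np^{hj}}(1-\tau^{p^{hj}-a}z_j)$$
is nilpotent. The second factor maps to $1 \in \pi_0(X \otimes M)$ and is thus a
unit. So $\tau$ is nilpotent and $X^{t\T}$ is $K(h)$-acyclic, a contradiction.

We obtain a map $D \ra E(V)$. Lemma \ref{lem:roof}, applied to this map and to $q_0$,
yields a valuative $\Lambda_L$-algebra $O$ under $X^{t\T}$. Since $X$ is complex
oriented, $X^{tC_p} \simeq e^{tC_p} \otimes_\Lambda X^{t\T}$. We therefore have an
equivariant map
$$ \THH(r) \lra X \xrightarrow{\ \varphi\ } X^{tC_p} \lra Z(O),$$
and we let $\rho$ be its restriction to $r$. The map is the unique equivariant
extension of $\rho$, so on $K(r)$ it induces the character. By the definition of $X$,
the map $K(r) \ra X^{h\T}$ factors through $e_L$, and on $e_L$ the Frobenius is the
unit map. Thus $(O,\rho)$ is a chart for $y$.

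The shift of the diagram is an endomorphism of the $e_L$-algebra $D$ that induces
$\varphi$ on $\pi_0$. Precomposing $D \ra E(V)$ with it replaces $\bar\tau$ by
$\bar\tau^{p^h}$ and so produces a second chart. The cyclotomic Frobenius of
$\THH(\W(k))^\wedge_p \simeq \W(k)$ is induced by the Frobenius of $k$, whereas $e_L$
is fixed. This gives the claim about the twists.
\end{proof}

Together with Lemma \ref{lem:sharp} this proves the following.

\begin{thm} \label{thm:lift}
Let $R$ be $T(n)$-local. For every $y \in \PP(R)$ there is a geometric point
$R \ra F(C)$ such that $y$ lifts to $\PP(F(C))$.
\end{thm}

\begin{rem} \label{rem:tensor}
Two valuative $\Lambda_L$-algebras $O$ and $O'$ can be compared inside
$O'' = O \otimes_{\Lambda_L} O'$. The sequence $\m$ is regular on $\pi_0O$ and $V$ is
flat over $L[[\tau]]$. Hence $O''/\m$ is even with
$\pi_0(O''/\m) = V \otimes_{L[[\tau]]} V'$. This ring has no $\tau$-torsion and is
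non-zero modulo $\tau$, so $(O'')^\eta \neq 0$.
\end{rem}

\section{Group actions} \label{sec:groups}
Let $G = \mathbb{S}_n \rtimes \mathrm{Gal}(k/\F_p)$ be the automorphism group of $F$.
Then $F$ is a pro-$G$-Galois extension of the $K(n)$-local sphere \cite{DH,Ro}. In
particular $L_{K(n)}(F \otimes F) \simeq C(G,F)$, and evaluation at $g$ restricts to
the identity and to $g$ on the two factors. The group $G$ acts on $\PP(F)$ from the
right. We determine this action.

For $T(n)$-local $R$ let $R[\omega] = R[\omega^{(n)}_{p^\infty}]$ be the cyclotomic
extension of \cite{CSY}. It is a pro-$\Z_p^\times$-Galois extension. For the
$K(n)$-local sphere it corresponds to a character $\chi \colon G \ra \Z_p^\times$,
which on $\mathbb{S}_n$ is the determinant and hence surjective \cite{W,CSY}. So
$\Comp(F[\omega])$ is a $\Z_p^\times$-torsor on which $G$ acts through $\chi$.

\begin{thm} \cite[theorem B]{BCSY} \label{thm:cyclo}
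There is a natural $\Z_p^\times$-equivariant equivalence
$$\K(R)[\omega^{(h)}_{p^\infty}] \simeq \K(R[\omega]).$$
It is a direct factor of the assembly map
$\K(R)[B^{n+1}C_{p^\infty}] \ra \K(R[B^nC_{p^\infty}])$.
\end{thm}

We fix a map from the cyclotomic extension of the $T(h)$-local sphere to $E$. This
yields a natural ring map $\K(R[\omega]) \ra \K_E(R)$. An idempotent $\varepsilon$ of
$R[\omega]$ defines a summand of the unit module and thus an idempotent
$[\varepsilon]$ of $\K_E(R)$. Evaluating these at a point defines a natural continuous
map
$$ c_R \colon \PP(R) \lra \Comp(R[\omega]).$$

A class $x \in \pi_0(\K_E(R) \otimes M)$ has a \emph{value} $y(x) \in L$ at each point
$y \colon \K_E(R) \ra E(L)$, obtained by reduction modulo $\m$.

\begin{lem} \label{lem:transitive}
The action of $G$ on $\PP(F)$ is transitive, and all values of classes in
$\pi_0(\K_E(F) \otimes M)$ lie in $k$.
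\end{lem}
\begin{proof}
Take two maps $y,y' \colon \K_E(F) \ra E(L)$ and choose charts for them. With $O''$ as
in Remark \ref{rem:tensor} we get a map $C(G,F) \ra (O'')^\sharp$. Its character and a
point of $(O'')^\eta$ give a point of $\K_E(C(G,F)) \simeq C(G,\K_E(F))$. Such a point
factors through the evaluation at some $g \in G$. Hence $y'$ and $yg$ become homotopic
over an extension of $L$.

The function $g \mapsto (yg)(x)$ is locally constant, because it comes from an element
of $C(G,\pi_0(\K_E(F) \otimes M))$. So it has finite image. We can take for $y'$ the
composite of $y$ with any automorphism of $L$ over $k$. Thus $y(x)$ has finitely many
conjugates and lies in $k$.
\end{proof}

\begin{prop} \label{prop:F}
The map $c_F$ is bijective. So the stabilizer of each point of $\PP(F)$ is
$H = \ker \chi$.
\end{prop}
\begin{proof}
We construct a point $y_0$ whose stabilizer $H'$ is $H$. As $c_F$ is equivariant, any
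stabilizer is contained in $H$. It is closed, because the orbit map is induced by a
map $\K_E(F) \ra C(G,E(L))$ and so is continuous.

Apply the proof of Lemma \ref{lem:transitive} to the two charts of a single point that
are given by Proposition \ref{prop:chart}. The two maps from $\W(k)$ to $(O'')^\sharp$
differ by the Frobenius. So the resulting element $g$ of the stabilizer maps to a
topological generator of $\mathrm{Gal}(k/\F_p)$, and $H'$ maps onto this group. It
remains to arrange that $H \cap \mathbb{S}_n \subset H'$.

The $K(h)$-local colimit of $E^{B\T}$ along the $p$-th power map of $\T$ is $E(B)$,
where $B$ is the perfection of $k[[\bar\tau]]$. This follows from \eqref{eq:pseries}
and Theorem \ref{thm:bsy} (3). Let $C$ be the completed algebraic closure of
$k((\bar\tau))$, with valuation ring $V$. Lemma \ref{lem:roof}, applied to
$\Lambda \leftarrow e^{h\T} \ra E(V)$, gives a valuative $\Lambda$-algebra $O$. Every
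continuous automorphism $\sigma$ of $C$ that fixes $k$ and $\bar\tau$ is induced by an
endomorphism of $O$. Choose an isomorphism over $C$ between the Honda formal group and
$\G_\alpha$, in the notation of Lemma \ref{lem:sharp}. It defines a map
$F \ra O^\sharp$, and we let $y_0 \colon \K_E(F) \ra O^\eta = E(C)$ be its character.

Let $\Gamma$ be the automorphism group of the algebraic closure of $k((\alpha))$ in
$C$. Its action on the chosen isomorphism defines $\mu \colon \Gamma \ra \mathbb{S}_n$.
This is the monodromy of the universal deformation of height $n+1$ along its height $n$
locus, and it is surjective by a theorem of Gross \cite[theorem 3.5]{G}. The $p$-power
torsion points of $\G_\alpha$ in the maximal ideal of $V$ form a group
$\mathbb{Q}_p/\Z_p$, on which $\Gamma$ acts through some
$\nu \colon \Gamma \ra \Z_p^\times$.

By construction $\pi_0O$ contains elements $\tau_j$ with $\tau_0 = \tau$ and
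$[p](\tau_{j+1}) = \tau_j$. The $\theta(\tau_j)$ are torsion points of $\G_\alpha$, and
$\theta(\tau_j) \equiv \bar\tau^{1/p^{hj}}$ modulo $\alpha$. Therefore
$$ \bar\tau = \lim_j \theta(\tau_j)^{p^{hj}}.$$
It follows that the algebraic closure of $k((\alpha))$ is dense in $C$ and that each
$\sigma \in \ker \nu$ fixes $\bar\tau$. The corresponding endomorphism of $O$ is
$e$-linear and acts by $\sigma$ on the residue field of $O^\sharp$. So it changes the
map $F \ra O^\sharp$ by $\mu(\sigma)$. By naturality of the character,
$\mu(\ker \nu) \subset H'$.

We now have surjections
$\nu(\Gamma) \ra \mathbb{S}_n/\mu(\ker\nu) \xrightarrow{\chi} \Z_p^\times$. A closed
subgroup of $\Z_p^\times$ that maps onto $\Z_p^\times$ is isomorphic to it, and a
continuous surjective endomorphism of $\Z_p^\times$ is bijective. Hence
$\mu(\ker\nu) = H \cap \mathbb{S}_n$.
\end{proof}

\section{Rigidity} \label{sec:rigid}
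Let $B$ be a domain that is \'etale over $k[T] = k[T_1,\ldots,T_N]$ and let
$b \colon B \ra k$ be a point over the origin. Choose an \'etale lift of $B$ to
$W(k)[T]$. It is realized by an \'etale algebra $S_B$ over the monoid ring $\W(k)[T]$
\cite[\S 7.5]{HA}. For a $\W(k)$-algebra $A$ we write $A[B] = A \otimes_{\W(k)} S_B$.

Let $P_j$ be the pointed monoid ring $S[T]/(T_1,\ldots,T_N)^j$. By \'etaleness, $b$
extends to compatible maps $S_B \ra \W(k) \otimes P_j$. In particular it gives a section
$b_*$ of the projection $\pi \colon \PP(F[B]) \ra \PP(F)$.

Let $(O,\rho)$ be a chart for a point of $\PP(F)$. We view $\Lambda$ and $O$ as
$\W(k)$-algebras by means of the twist, so that $\rho$ is $\W(k)$-linear. Then $\rho$
induces a character
$$ \psi \colon \K_E(F[B]) \lra O[B]^\eta.$$
Taylor expansion at $b$ maps the target to
$O^\eta[[T]] = \lim_j O^\eta \otimes P_j$.

\begin{lem} \label{lem:constant}
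The composite $\K_E(F[B]) \ra O^\eta[[T]]$ is homotopic to
$$ \K_E(F[B]) \xrightarrow{\ b\ } \K_E(F) \lra O^\eta \lra O^\eta[[T]].$$
\end{lem}
\begin{proof}
Grade $P_j$ by total degree. The equivariant map $\THH(P_j) \ra P_j$ factors through the
truncation $Q_j$ of $\THH(P_j)$ to weights less than $j$. With $Z = Z(O)$, the composite
therefore factors through
$$ \lim_j L_{K(h)}((Z \otimes Q_j)^{h\T}).$$
The spectrum $Q_j$ is the sum of $S$ and the suspension spectra of finitely many
non-trivial products of circles $\T/C_w$. These are finite $\T$-complexes with finite
isotropy. Each $(Z \otimes (\T/C_w)_+)^{h\T}$ is a shift of $O/[pw](t)$ and so is
$K(h)$-acyclic. Thus the unit map from $O^\eta$ to the above limit is an equivalence. The
composite factors through the constants, and setting $T=0$ identifies it.
\end{proof}

An embedding of $B$ into a perfect field $C_1$ induces a map $S_B \ra \W(C_1)$ that sends
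the $T_i$ to Teichm\"uller representatives. This gives a map $F[B] \ra F(C_1)$.

\begin{lem} \label{lem:generic}
If $y \in \PP(F[B])$ lifts to $\PP(F(C_1))$, then $y = b_*\pi(y)$.
\end{lem}
\begin{proof}
Choose a chart $(O,\rho)$ for a lift of $y$, and let $\beta \colon \W(C_1) \ra O$ be the
lift of $\rho$. Put $O'' = O \otimes_\Lambda O$. Define $O[B] \ra O''$ by the first
inclusion on $O$, and by $\beta$ followed by the second inclusion on $S_B$. Consider
$$ (O'')^\eta \longleftarrow O[B]^\eta \lra O^\eta[[T]].$$
Modulo $\m$ these spectra are even, and on $\pi_0$ we get
$$ (V \otimes_{k[[\tau]]} V)^\wedge_\tau[\tau^{-1}] \longleftarrow
(V \otimes_k B)^\wedge_\tau[\tau^{-1}] \lra C[[T]].$$
Both maps are injective. Indeed, all the lattices involved have no $\tau$-torsion, so it
suffices to note that $V/\tau \otimes_k B$ injects into $V/\tau \otimes_k V/\tau$ and
into $(V/\tau)[[T]]$. The first holds because the field $C_1$ injects into $V/\tau$, and
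the second because the domain $B$ injects into $k[[T]]$.

In particular the middle ring is a domain. If we invert lifts of all its non-zero
elements, then $O[B]^\eta/\m$ becomes a field spectrum and the two outer terms remain
non-zero modulo $\m$. Hence the $K(h)$-local pushout of the diagram is non-zero. Choose a
point of it and let $w \in \PP(F[B])$ be its restriction along $\psi$.

By Lemma \ref{lem:constant} we have $w = b_*\pi(y)$. On the other hand, $w$ and $y$ are
obtained from one point of $(O'')^\eta$ by means of two maps $F[B] \ra (O'')^\sharp$ which
agree on $S_B$. These combine to a map out of
$$ L_{K(n)}(F \otimes_{\W(k)} F)[B] \simeq C(\mathbb{S}_n, L_{K(n)}F[B]).$$
As in Lemma \ref{lem:transitive} we conclude that $y = wg$ for some
$g \in \mathbb{S}_n$, acting on the factor $F$. Since $b_*$ is equivariant, $y$ lies in
the image of $b_*$.
\end{proof}

\begin{prop} \label{prop:rigid}
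For every algebraically closed field $C_1 \supset k$ the map
$\PP(F(C_1)) \ra \PP(F)$ is bijective.
\end{prop}
\begin{proof}
Let $B^{\mathrm{pf}}$ be the perfection of $B$. Then $F(B^{\mathrm{pf}})$ is the
$T(n)$-local colimit of the $F[B^{1/p^j}]$, formed with the coordinates $T_i^{1/p^j}$. So
Lemma \ref{lem:generic} also holds for $F(B^{\mathrm{pf}})$. By generic smoothness $C_1$
is a filtered union of subrings of the form $B^{\mathrm{pf}}$, and injectivity follows.
Each $F \ra F(B^{\mathrm{pf}})$ has a retraction, which gives surjectivity.
\end{proof}

Fix a point $y_0 \in \PP(F)$. Let $A$ be a $K(n)$-local commutative $F$-algebra. A
geometric point of $A$ is represented by a map of $F$-algebras $A \ra F(C_1)$. We restrict
the unique lift of $y_0$ along this map and obtain
$$ \Theta_A \colon \Pt(A) \lra \PP(A).$$
By Proposition \ref{prop:rigid} this is well defined and natural in $A$.

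\begin{lem} \label{lem:components}
If $B$ is any finitely generated $k$-algebra, then $\Theta_{F(B^{\mathrm{pf}})}$ is
constant on the connected components of $\Spec B$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:generic}, $\Theta$ has the same value at the generic point of an
irreducible variety and at each of its smooth closed points. It therefore suffices to
compare two closed points of one irreducible component. They lie in the image of a smooth
connected curve, and the same observation applies to this curve.
\end{proof}

\section{The geometric points of $K(R)$} \label{sec:main}
We can now prove the main result. By Theorem \ref{thm:input} (1) it applies to every
$T(n+1)$-acyclic commutative ring spectrum, after replacing this by its
$T(n)$-localization.

\begin{thm} \label{thm:main}
Let $n \geq 1$ and let $R$ be a $T(n)$-local commutative ring spectrum.
\begin{enumerate}
\item The map $c_R \colon \PP(R) \ra \Comp(R[\omega])$ is a homeomorphism.
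\item Evaluation at the points is a surjective map of graded rings
$$ \pi_*(E \otimes M \otimes K(R)) \lra C(\Comp(R[\omega]),k)[u^{\pm1}],$$
and its kernel is the set of nilpotent elements.
\item There is a natural homeomorphism $\Pt(L_{T(n+1)}K(R)) \cong \Comp(R)$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Let $A = L_{K(n)}(F \otimes R)$ and let $\Theta \colon \Pt(A) \ra \PP(R)$ be
$\Theta_A$ followed by restriction. By Theorem \ref{thm:lift} every element of $\PP(R)$
comes from some $\PP(F(C))$. By Lemma \ref{lem:transitive} we can change the $F$-algebra
structure of $F(C)$ so that it lies over $y_0$. Thus $\Theta$ is surjective. It is
$H$-invariant by Proposition \ref{prop:F}.

We show that $\Theta$ factors through $\Comp(A)$. Let $y_1 \neq y_2$ be points of
$\K_E(R)$. Write the target of $y_1$ as a filtered colimit of compact $\K_E(R)$-modules
$N_i$. The unit of $M$ defines a map from the compact module $\K_E(R) \otimes M^\vee$ to
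this colimit. It is non-zero at $y_1$, and the colimit vanishes at $y_2$. For large $i$ we
get a map $f \colon \K_E(R) \otimes M^\vee \ra N_i$ that vanishes at $y_2$ but not at
$y_1$. Let $U \subset \PP(R)$ be the set where $f$ vanishes.

Choose a tight map $A \ra F(B)$ by Proposition \ref{prop:cover}. By compactness, the base
change of $f$ to $\K_E(F(B))$ is defined over $\K_E(F(B_0^{\mathrm{pf}}))$ for some
finitely generated $B_0 \subset B$. Lemma \ref{lem:components} shows that the preimage of
$U$ in $\Spec B$ is split. Hence $\Theta^{-1}(U)$ is split, and preimages of $y_1$ and
$y_2$ lie in different components of $A$.

We have obtained maps
$$ \Comp(A)/H \xrightarrow{\ \Theta\ } \PP(R) \xrightarrow{\ c_R\ } \Comp(R[\omega]),$$
of which the first is surjective. By naturality, the composite is induced by the map
$R[\omega] \ra A$ that belongs to $c_F(y_0)$. Now $A$ is a pro-$H$-Galois extension of
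$L_{K(n)}R[\omega]$, and an invariant idempotent of a finite Galois extension comes from
the base. Together with Corollary \ref{cor:telescope} this shows that the composite is
bijective. So $c_R$ is a continuous bijection of compact Hausdorff spaces.

(2) The source is $\pi_*(\K_E(R) \otimes M)$. Let $x$ be a class of degree zero. Each of
its values is attained at a point of some $\K_E(F(C_1))$, where $x$ is defined over some
$F[B]$. Lemmas \ref{lem:generic} and \ref{lem:transitive} show that the value lies in $k$.
For $a \in k$, the set where $x$ has the value $a$ is the support of the compact cofibre
of $x-[a]$, and hence it is open. So evaluation is well defined. It is surjective because
of the idempotents $[\varepsilon]$. A class in its kernel is nilpotent at every point and
therefore nilpotent.

(3) The idempotents of $R$ define a continuous map $\Pt(\K(R)) \ra \Comp(R)$. Restriction
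$\PP(R) \ra \Pt(\K(R))$ is surjective and invariant under the automorphisms of $E$. These
act on $\Comp(R[\omega])$ through the cyclotomic character of height $h$, which is
surjective. As $\Comp(R[\omega])/\Z_p^\times = \Comp(R)$, the claim follows from (1).
\end{proof}

\begin{cor}
For a map $R \ra R'$ of $T(n)$-local commutative ring spectra,
$L_{T(n+1)}K(R) \ra L_{T(n+1)}K(R')$ detects nilpotence if and only if no non-zero
idempotent of $\pi_0R$ maps to zero.
\end{cor}

\section{The involution} \label{sec:inv}
Richter's involution is built from the transposition of matrices and an anti-involution of
the coefficients \cite[\S 4]{Ri}. We work with its counterpart for ring spectra and do not
use the combinatorial model. Passing to dual modules defines an automorphism $\iota$ of the
commutative ring spectrum $K(R)$. If $\zeta$ is an involution of $R$, then we put
$\iota_\zeta = \iota \circ K(\zeta)$.

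\begin{prop} \label{prop:inv}
Under the identifications of Theorem \ref{thm:main}, $\iota_\zeta$ acts on
$\Comp(R[\omega])$ as the composite of $\zeta$ with $-1 \in \Z_p^\times$.
\end{prop}
\begin{proof}
By naturality of $c_R$ we may assume that $\zeta$ is the identity. The assembly map in
Theorem \ref{thm:cyclo} is defined by the tautological family of invertible
$R[B^nC_{p^\infty}]$-modules over $B^{n+1}C_{p^\infty}$. Duality inverts invertible
modules. So $\iota$ acts on $\K(R)[\omega^{(h)}_{p^\infty}]$ by $\iota$ on $\K(R)$ and by
$-1$ on the roots of unity. The classes $[\varepsilon] \in \pi_0\K(R[\omega])$ are
self-dual. Hence the action of $\iota$ on the factor $\K(R)$ alone has the same effect on
them as $-1$.
\end{proof}

\subsection{Complex $K$-theory}
Let $n=1$. The cyclotomic extension of the $K(1)$-local sphere is $KU_p$, so
$KU_p[\omega] \simeq C(\Z_p^\times,KU_p)$. At every prime we obtain
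$$ \pi_*(E \otimes M \otimes K(ku))/(\text{nilpotent elements}) \cong
C(\Z_p^\times,k)[u^{\pm1}].$$
The involution $\iota$ acts freely on the points. So there is an idempotent $\varepsilon$
with $\iota(\varepsilon) = 1-\varepsilon$, and in particular $\iota$ is non-trivial on the
$K(2)$-localization of $K(ku)$. Complex conjugation $\zeta$ also acts by $-1$. The
hermitian involution $\iota_\zeta$, whose analogue appears at the end of \cite{Ri},
therefore fixes all points, and $x - \iota_\zeta(x)$ is nilpotent for every class $x$.

\subsection{Real $K$-theory}
Here the set of components is $\Z_p^\times/\{\pm 1\}$. Thus $x-\iota(x)$ is nilpotent for
all $x \in \pi_*(E \otimes M \otimes K(ko))$. Duality is rationally non-trivial on both
$K(ku)$ and $K(ko)$, but only on $K(ku)$ is it visible at height two modulo nilpotent
elements.

\subsection{The monochromatic spheres}
The cyclotomic extension of the $K(n)$-local sphere is connected, because $\chi$ is
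surjective. By Corollary \ref{cor:telescope} the same holds for the $T(n)$-local sphere.
For these monochromatic analogues of Waldhausen's $A(*)$ the ring
$\pi_*(E \otimes M \otimes K(R))$ is thus $k[u^{\pm1}]$ modulo nilpotent elements.

\end{document}
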